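\documentclass[a4paper,reqno,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[The strong comparison principle for the $p$-Laplacian]{The strong comparison principle for the $p$-Laplacian with a nonvanishing source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a weak subsolution $u$ and a weak supersolution $v\ge u$ of
$$-\Delta_p u=f(x,u).$$
The main result is that, for every $1<p<\infty$, either $u<v$ or $u\equiv v$, provided that $f$ is continuous, one-sided Lipschitz in $u$, and nonzero at the contact points. This removes the restriction $p>\frac{2N+2}{N+2}$ and the smoothness of $f$ from the theorem of Damascelli and Sciunzi. We also show that, in the singular range, the Harnack inequality for differences of solutions holds if and only if $p>\frac32$.
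\end{abstract}

\section{Introduction and statement of the main results}

We study ordered pairs of weak sub- and supersolutions
\begin{equation}\label{pb}
\left\{\begin{aligned}
&-\Delta_p u\le f(x,u),\qquad -\Delta_p v\ge f(x,v)\qquad&&\text{in }\Omega,\\
&u\le v&&\text{in }\Omega,\\
&u,v\in W^{1,p}_{\loc}(\Omega)\cap C(\Omega),
\end{aligned}\right.
\end{equation}
where $\Omega\subset\R^N$ is a domain, $N\ge2$, $1<p<\infty$ and $\Delta_pu=\dv(|\n u|^{p-2}\n u)$. Throughout, $f$ is a locally bounded Carath\'eodory function such that, for every compact $K\subset\Omega$ and every bounded interval $I$, there is $\Lambda>0$ for which
\begin{equation}\label{lip}
s\mapsto f(x,s)+\Lambda s\quad\text{is nondecreasing in $I$, for a.e. }x\in K.
\end{equation}
The \emph{strong comparison principle} is the alternative
\begin{equation}\label{scp}
\text{either}\quad u<v\ \text{ in }\Omega\qquad\text{or}\qquad u\equiv v\ \text{ in }\Omega .
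\end{equation}
It is the basic tool behind moving planes, sliding and the method of sub- and supersolutions.

For $p=2$ the alternative \eqref{scp} is Hopf's maximum principle. For $p\ne2$ the same argument works near a contact point where the gradient is not zero, see \cite{T1,D}. The difficulty is contact at critical points, where the operator is degenerate or singular. This can be excluded under global hypotheses, such as Dirichlet boundary conditions together with an ordering of the right-hand sides \cite{GV,CT}.

Without any assumption on the source, \eqref{scp} is false. If $p>2$, the functions $0$ and $|x_1|^{p/(p-2)}$ solve the same equation $\Delta_pw=cw$, and they touch on a hyperplane where the source vanishes. For $p$-harmonic functions \eqref{scp} is known in the plane \cite{Man}. It is a well-known open problem in higher dimension, and we do not address it here.

We are concerned with sources that do not vanish. The fundamental result in this case is due to Damascelli and Sciunzi \cite{DS2}. Using the summability of $1/|\n u|$ obtained in \cite{DS1}, they proved a Harnack inequality for $v-u$. From it they deduced \eqref{scp} when one of the two functions is a solution, $f$ is positive and Lipschitz, and
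\begin{equation}\label{range}
p>\frac{2N+2}{N+2}.
\end{equation}
See \cite{Sci} for local versions and extensions. The bound \eqref{range}, which tends to $2$ as $N\to\infty$, has passed into many applications, for instance \cite{FMS,EFMS}. In their proof of radial symmetry for
\begin{equation}\label{hardy}
-\Delta_pu-\frac{\gamma}{|x|^p}u^{p-1}=u^{p^*-1}\qquad\text{in }\R^N,
\end{equation}
Oliva, Sciunzi and Vaira \cite[Section 2]{OSV} point out that no result dispenses with \eqref{range}. They get around it by an analysis of the components of $\{\n u\neq0\}$. We are not aware of a later result that removes this restriction.

Our main result holds for all exponents, and it requires only continuity of $f$ in $x$.

\begin{theorem}\label{main}
Let $1<p<\infty$, let $f$ be continuous and satisfy \eqref{lip}, and let $u,v$ satisfy \eqref{pb}. Assume that $f(x,u(x))\neq0$ at every point where $u(x)=v(x)$. Then \eqref{scp} holds.
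\end{theorem}

In particular, let $u\le v$ satisfy $-\Delta_pu+\Lambda u\le-\Delta_pv+\Lambda v$, and suppose that one of them, call it $w$, solves $-\Delta_pw=F$ with $F$ continuous and nowhere zero. Then \eqref{scp} holds: take $f(x,s)=F(x)+\Lambda(w(x)-s)$. This contains the theorem of \cite{DS2}. It also applies to a positive solution of \eqref{hardy}, $\gamma\ge0$, and its reflections, for every $1<p<N$.

In the degenerate case continuity can be dropped as well.

\begin{theorem}\label{rough}
Let $p\ge2$, let $f$ satisfy \eqref{lip} and let $u,v$ satisfy \eqref{pb}. Assume that every contact point has a neighbourhood in which either $f(x,u(x))\ge c_0$ a.e.\ or $f(x,u(x))\le-c_0$ a.e., for some $c_0>0$. Then \eqref{scp} holds.
\end{theorem}

We do not know whether Theorem \ref{rough} holds for $p<2$. The strong maximum principle for directional derivatives was also proved in \cite{DS2} under \eqref{range}. We obtain it in the whole singular range.

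\begin{theorem}\label{deriv}
Let $1<p\le2$, let $e$ be a unit vector, and let $f$ be locally Lipschitz and nondecreasing with respect to $x$ in the direction $e$. Let $u\in C^1(\Omega)$ solve $-\Delta_pu=f(x,u)$, with $f(x,u(x))\ne0$ and $\partial_eu\ge0$ in $\Omega$. Then either $\partial_eu>0$ or $\partial_eu\equiv0$ in $\Omega$.
\end{theorem}

The last result shows that Theorem \ref{main} cannot be reached by improving the Harnack inequality of \cite{DS2}, and it gives the exact range of that inequality.

\begin{theorem}\label{harnack}
\emph{(i)} Let $\frac32<p\le2$, and let $f$ be continuous and locally Lipschitz in its second variable. Let $u\in C^1(\Omega)$ solve $-\Delta_pu=f(x,u)$, with $f(x_0,u(x_0))\ne0$. Then there is $R>0$ such that every solution $v\ge u$ in $B_{4R}(x_0)$ with $\|v\|_{C^1}\le L$ satisfies
$$\sup_{B_R(x_0)}(v-u)\le C\inf_{B_R(x_0)}(v-u),$$
where $C$ depends on $v$ only through $L$.

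\emph{(ii)} Let $1<p\le\frac32$. There are solutions $v_j>u$ of $-\Delta_pw=1$ in $(-1,1)^N$, with $v_j\to u$ in $C^1_{\loc}$, such that for all $0<R<1$ and $\theta>0$
$$\inf_{B_R(0)}(v_j-u)\Big/\|v_j-u\|_{L^\theta(B_R(0))}\longrightarrow0 .$$
\end{theorem}

The proof of Theorem \ref{main} has two parts. The first is linear. Positive supersolutions of the linearized equation may vanish on the critical set, but we show that they are bounded below by $|\n u|^{\beta}$, with $\beta$ slightly larger than $1$ (Theorem \ref{lower}). The second is nonlinear. We insert a monotone family of solutions $u_t$ between $u$ and $v$. The linear bound becomes the Hamilton--Jacobi inequality $\partial_tu_t\ge c|\n u_t|^\beta$. Integrating it shows that $v$ is almost minimal at a contact point, which is incompatible with a positive source.

Several ingredients are borrowed. The differential inequality for $|\n u|$ is Bernstein's classical computation. The use of a nonvanishing source to bound $|D^2u|$ from below comes from \cite{DS1}. Measuring the gap between two solutions by the distance between their level sets goes back to Caffarelli \cite{Caf}. The induction on shrinking balls in Theorem \ref{lower} is reminiscent of the proof of the boundary Harnack principle in \cite{DSS}.

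\subsection{Notations}
We set $p'=\frac p{p-1}$ and $a(\xi)=|\xi|^{p-2}\xi$. Given $u\in C^1$, we write
$$q=|\n u|,\qquad X=a(\n u),\qquad Z_u=\{q=0\},$$
and, outside $Z_u$,
$$\nu=\frac{\n u}q,\qquad A=Da(\n u)=q^{p-2}\big(I+(p-2)\nu\otimes\nu\big),\qquad|\xi|_A^2=A\xi\cdot\xi .$$
Thus $|\xi|_A^2$ is comparable to $q^{p-2}|\xi|^2$. The mean value of $z$ on a ball $B$ is $(z)_B$, and $\mathbf 1_E$ is the characteristic function of $E$. Balls whose centre is not indicated are concentric. The letters $c,C$ denote positive constants that may vary from one occurrence to the next.

\section{Preliminaries and known technical results}

We begin with the comparison principle away from critical points.

\begin{theorem}[Theorem 1.4 of \cite{D}]\label{damascelli}
Let $u\le v$ be $C^1$ functions with $-\Delta_pu+\Lambda u\le-\Delta_pv+\Lambda v$ in an open set. If $u(x_0)=v(x_0)$ and $x_0\notin Z_u\cap Z_v$, then $u\equiv v$ near $x_0$.
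\end{theorem}

\begin{theorem}[\cite{Di,T2,CM}]\label{reg}
Let $u$ be a bounded weak solution of $-\Delta_pu=F\in L^\infty(B_{4R})$. There is $\alpha=\alpha(N,p)\in(0,1)$ such that $\|u\|_{C^{1,\alpha}(\overline B_{3R})}$ is bounded in terms of $N,p,R,\|u\|_\infty,\|F\|_\infty$. Moreover $X\in W^{1,2}_{\loc}(B_{4R})$. In particular $u\in W^{2,2}_{\loc}$ outside $Z_u$.
\end{theorem}

\begin{theorem}[Theorems 8.18, 8.20 and 8.22 of \cite{GT}]\label{moser}
Let $\mathcal A$ be a measurable symmetric matrix with $\mu I\le\mathcal A\le K\mu I$ in $B_{4\ell}(x)$, and let $0\le\Lambda\le\mu\ell^{-2}$. If $z\ge0$ is continuous and $-\dv(\mathcal A\n z)+\Lambda z\ge0$ weakly, then
\begin{equation}\label{wh}
(z)_{B_{2\ell}(x)}\le Cz(x).
\end{equation}
If $z$ is a solution, then also $c\,z(x)\le z(y)\le z(x)\big(1+C(|y-x|/\ell)^{\alpha_1}\big)$ for $y\in B_{\ell/2}(x)$. The constants $c,C,\alpha_1>0$ depend only on $N$ and $K$.
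\end{theorem}

\begin{lemma}[\cite{BG}, Lemma 3 of \cite{Mo}]\label{bg}
Let $\phi>0$ be continuous in $\overline B_{2R}$. Assume that $|\{\log\phi>t\}|\le C/t$ for $t>0$, and that
$$\sup_{B_s}\phi\le\Big(C(r-s)^{-d}\int_{B_r}\phi^\gamma\Big)^{1/\gamma}\qquad\text{for }R\le s<r\le2R,\quad0<\gamma\le1 .$$
Then $\sup_{B_R}\phi$ is bounded in terms of $N,R,C,d$.
\end{lemma}

\begin{remark}\label{elem}
\rm We shall also use three elementary facts.

(a) Let $\Lambda\ge0$ and $G\in L^\infty$. The equation $-\Delta_pw+\Lambda w=G$ in a ball or a cube, with bounded $W^{1,p}$ boundary data, has a unique bounded weak solution. Sub- and supersolutions that are ordered on the boundary are ordered inside.

(b) Where $Q=|\n u|+|\n v|>0$, we have $a(\n v)-a(\n u)=\bar A\n(v-u)$ with
$$\bar A=\int_0^1Da\big(\n u+\theta\n(v-u)\big)\,d\theta,\qquad cQ^{p-2}I\le\bar A\le CQ^{p-2}I .$$

(c) Let $E$ be an open subset of a ball $B$, and let $V\in C(B)$ vanish on $\partial E\cap B$ and have weak gradient in $L^2(E)$. Then $V\mathbf 1_E\in W^{1,2}_{\loc}(B)$, with gradient $\mathbf 1_E\n V$. To see this, approximate $V$ by $(|V|-\delta)^+\operatorname{sign}V$.
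\end{remark}

\section{Estimates near the critical set}

Here we bound positive supersolutions of the linearized equation from below by a power of $q$. Outside $Z_u$ we set
$$g=\log q,\qquad M=\frac{|D^2u|}{q},\qquad\mathcal B=\sum_{i=1}^N|\n\nu_i|_A^2 .$$
The first lemma involves no derivative of the source.

\begin{lemma}\label{bochner}
Let $u\in C^1$ solve $-\Delta_pu=F$, with $F\ge\frac12$ bounded. Then, a.e.\ outside $Z_u$,
\begin{equation}\label{M}
q^{p-1}M\ge c,\qquad|\n g|_A^2+\mathcal B\ge c\,q^{p-2}M^2 .
\end{equation}
For every $\zeta\in W^{1,2}\cap L^\infty$ with compact support outside $Z_u$,
\begin{equation}\label{id}
\int A\n g\cdot\n\zeta+\int\big(\mathcal B-|\n g|_A^2\big)\zeta=-\int(F-1)\dv\Big(\frac{\zeta\nu}q\Big).
\end{equation}
If $\zeta\ge0$ and $|F-1|\le\e$, the right-hand side of \eqref{id} is at most
\begin{equation}\label{err}
\e\int q^{-1}|\n\zeta|+C\e\int q^{p-2}M^2\zeta .
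\end{equation}
Here $c$ and $C$ depend only on $N$ and $p$.
\end{lemma}

\begin{proof}
The equation reads $-\operatorname{tr}(AD^2u)=F$ a.e., which gives the first inequality in \eqref{M}. We have $\n\partial_iu=q(\nu_i\n g+\n\nu_i)$ and $\sum_i\nu_i\n\nu_i=0$. Hence $M^2=|\n g|^2+\sum_i|\n\nu_i|^2$, which gives the second.

For $\psi\in W^{1,2}$ with compact support outside $Z_u$, differentiating the equation yields
$$\int A\n\partial_iu\cdot\n\psi=-\int(F-1)\,\partial_i\psi .$$
We take $\psi=\zeta\nu_i/q$, so that $\n\psi=q^{-1}(\nu_i\n\zeta+\zeta\n\nu_i-\zeta\nu_i\n g)$, and sum over $i$. This is \eqref{id}. Finally $|\dv(\zeta\nu/q)|\le q^{-1}(|\n\zeta|+CM\zeta)$, and $q^{-1}\le Cq^{p-2}M$ by \eqref{M}.
\end{proof}

We fix the constants
$$\sigma=\tfrac14\min\{1,p-1\},\qquad b=p+\frac2\alpha,\qquad k=\frac{2(4p+Nb)}\sigma\ge\frac{16}\sigma,$$
which depend only on $N$ and $p$. In the rest of this section we assume the following.

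\begin{itemize}
\item[(H1)] $-\Delta_pu=F$ in $B_{3R}$, with $|F-1|\le\e_0$ and $\|u\|_{C^{1,\alpha}(\overline B_{3R})}\le L$.
\item[(H2)] $D\subset B_{3R}\setminus Z_u$ is open, and $q=0$ on $\partial D\cap B_{3R}$.
\item[(H3)] $z\in W^{1,2}_{\loc}(D)\cap C(D)$ is nonnegative, and $-\dv(A\n z)+\Lambda z\ge0$ in $D$, where $\Lambda\ge0$.
\end{itemize}

The next lemma carries a lower bound for $z$ from the level $q=\kappa$ down to the level $q=\kappa^2$.

\begin{lemma}\label{step}
There are $\e_0=\e_0(N,p)\in(0,\frac12]$ and $\kappa_0=\kappa_0(N,p,\Lambda,R,L)\in(0,\frac12]$ with the following property. Assume \emph{(H1)--(H3)}, let $0<\kappa\le\kappa_0$ and $R\le r\le2R$, and set $\tau=\kappa^{(p-1)/2}$. If $z\ge1$ in $D\cap B_r\cap\{q\ge\kappa\}$, then
$$z\ge\kappa^\sigma\Big(\frac q\kappa\Big)^{1+\sigma}\qquad\text{in }D\cap B_{r-2\tau}\cap\{\kappa^2\le q\le\kappa\}.$$
\end{lemma}

\begin{proof}
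Let $\delta=\kappa^3$ and define in $D$
$$H=(1+\sigma)\log\frac{\min\{q,\kappa\}}\kappa-\log(z+\delta),\qquad W=e^{kH}\le\kappa^{-3k}.$$
In $D\cap B_r$ the inequality $H\ge0$ forces $\kappa^4\le q<\kappa$. We set $S=D\cap B_r\cap\{H>0\}$.

\medskip
\noindent{\bf Step 1:} a differential inequality for $H$.
Let $0\le\zeta\in W^{1,2}\cap L^\infty$ have compact support in $D\cap\{q<\kappa\}$. Testing (H3) with $\zeta/(z+\delta)$ gives
$$-\int A\n\log(z+\delta)\cdot\n\zeta+\int|\n\log(z+\delta)|_A^2\,\zeta\le\Lambda\int\zeta .$$
We add \eqref{id} multiplied by $1+\sigma$. On the support of $\zeta$ we have $\n\log(z+\delta)=(1+\sigma)\n g-\n H$, so Young's inequality gives
\begin{align*}
|\n\log(z+\delta)|_A^2-(1+\sigma)|\n g|_A^2&\ge\Big[\Big(1-\frac\sigma4\Big)(1+\sigma)^2-(1+\sigma)\Big]|\n g|_A^2-\frac4\sigma|\n H|_A^2\\
&\ge\frac\sigma2|\n g|_A^2-\frac4\sigma|\n H|_A^2 .
\end{align*}
By \eqref{M}, the left-hand side of the sum therefore contains the term $c\int q^{p-2}M^2\zeta$. For $\e_0$ small, half of it absorbs the second term in \eqref{err}. Moreover $q^{p-2}M^2\ge cq^{-p}$ and $\Lambda\le\Lambda\kappa^pq^{-p}$. For $\kappa_0$ small we obtain, with $c_1=c_1(N,p)>0$,
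\begin{equation}\label{H}
\int A\n H\cdot\n\zeta+c_1\int q^{-p}\zeta\le\frac4\sigma\int|\n H|_A^2\,\zeta+2\e_0\int q^{-1}|\n\zeta| .
\end{equation}

\medskip
\noindent{\bf Step 2:} an integral bound for $W$.
Let $0\le\eta\in C_c^\infty(B_r)$. By (H2), the function $\zeta=(W-1)^+\eta^2$ is admissible in \eqref{H}. In $S$ we have $\n\zeta=kW\eta^2\n H+2(W-1)\eta\n\eta$. We use $4/\sigma\le k/4$ and the inequalities
\begin{align*}
2\eta|\n H|_A|\n\eta|_A&\le\tfrac k4\eta^2|\n H|_A^2+Cq^{p-2}|\n\eta|^2,\\
2\e_0kq^{-1}|\n H|&\le\tfrac k4|\n H|_A^2+Ck\e_0^2q^{-p},\\
4\e_0q^{-1}\eta|\n\eta|&\le2\e_0^2q^{-p}\eta^2+2q^{p-2}|\n\eta|^2 .
\end{align*}
All the terms containing $\n H$ are absorbed, and we are left with
$$c_1\int_Sq^{-p}(W-1)\eta^2\le Ck\e_0^2\int_Sq^{-p}W\eta^2+C\int_Sq^{p-2}W|\n\eta|^2,\qquad C=C(N,p).$$
We now fix $\e_0$ so that also $Ck\e_0^2\le c_1/2$. Since $\kappa^4\le q<\kappa$ in $S$,
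$$\int_Sq^{-p}W\eta^2\le2\kappa^{-4p}\int\eta^2+C\kappa^{2p-2}\int_Sq^{-p}W|\n\eta|^2 .$$
Set $I(s)=\int_{S\cap B_s}q^{-p}W$ and $d=C_2\kappa^{p-1}$, with $C_2=C_2(N,p)$ large. A standard choice of $\eta$ gives
$$I(s)\le2|B_{2R}|\kappa^{-4p}+\tfrac12I(s+d)\qquad\text{whenever }s+d\le r .$$
We iterate this $n=\lfloor\tau/d\rfloor$ times, starting from $s=r-\tau$. We have $I(r)\le|B_{2R}|\kappa^{-4p-3k}$, and $2^{-n}\kappa^{-3k}\le1$ for small $\kappa$, because $\tau/d=C_2^{-1}\kappa^{-(p-1)/2}$. Hence $I(r-\tau)\le C\kappa^{-4p}$. As $q\le1$ in $S$ and $W\le1$ in $(D\cap B_r)\setminus S$, we conclude that
\begin{equation}\label{W}
\int_{D\cap B_{r-\tau}}W\le C\kappa^{-4p}.
\end{equation}

\medskip
\noindent{\bf Step 3:} the pointwise bound.
Let $x\in D\cap B_{r-2\tau}$ with $\kappa^2\le q(x)\le\kappa$, and let $\ell=\kappa^b$. For $\kappa_0$ small we have $4\ell\le\tau$, and $q(x)/2\le q\le2q(x)$ in $B_{4\ell}(x)$. By (H2) this ball lies in $D\cap B_{r-\tau}$. Also $\Lambda\ell^2\le\Lambda\kappa^{2p}$ is smaller than the least eigenvalue of $A$ in the ball. So \eqref{wh} applies to $z+\delta$, with a constant depending only on $N$ and $p$. By Jensen's inequality and \eqref{W},
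$$z(x)+\delta\ge c\,\big((z+\delta)^{-k}\big)_{B_{2\ell}(x)}^{-1/k}\ge c\Big(\frac{q(x)}\kappa\Big)^{1+\sigma}\kappa^{(4p+Nb)/k}=c\Big(\frac{q(x)}\kappa\Big)^{1+\sigma}\kappa^{\sigma/2}.$$
For $\kappa_0$ small the last quantity is at least $2\kappa^\sigma(q(x)/\kappa)^{1+\sigma}$. Since $\delta\le\kappa^{1+2\sigma}\le\kappa^\sigma(q(x)/\kappa)^{1+\sigma}$, the lemma follows.
\end{proof}

\begin{theorem}\label{lower}
Let $\e_0$ be as in Lemma \ref{step} and let $\beta=1+3\sigma$. There is $\kappa_0=\kappa_0(N,p,\Lambda,R,L)>0$ such that, if \emph{(H1)--(H3)} hold and $z\ge1$ in $D\cap B_{2R}\cap\{q\ge\kappa_0\}$, then
$$z\ge\min\{1,q\}^{\beta}\qquad\text{in }D\cap B_R .$$
\end{theorem}

\begin{proof}
Let $\kappa_{j+1}=\kappa_j^2$, $r_0=2R$ and $r_{j+1}=r_j-2\kappa_j^{(p-1)/2}$. We decrease the number $\kappa_0$ of Lemma \ref{step} so that $r_j\ge R$ for all $j$. Set $m_j=(\kappa_j/\kappa_0)^{1+2\sigma}$, and suppose that $z\ge m_j$ in $D\cap B_{r_j}\cap\{q\ge\kappa_j\}$, as is the case for $j=0$. Lemma \ref{step}, applied to $z/m_j$, gives
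$$z\ge m_j\kappa_j^\sigma(q/\kappa_j)^{1+\sigma}\qquad\text{in }D\cap B_{r_{j+1}}\cap\{\kappa_{j+1}\le q\le\kappa_j\}.$$
The right-hand side is at least $m_j\kappa_j^{1+2\sigma}=m_{j+1}$, so the induction continues. It is also at least $\kappa_j^{2\sigma}q^{1+\sigma}\ge q^{1+3\sigma}$, which is the claim.
\end{proof}

\section{Proof of the strong comparison principle}

The proofs of Theorems \ref{main} and \ref{rough} start with the same reduction to a pair of solutions.

Suppose that \eqref{scp} fails. Then the closed set $\{u=v\}$ has a boundary point $\bar x\in\Omega$. Hence there are arbitrarily small balls $B$ centred at $\bar x$ such that $u\not\equiv v$ on $\partial B$. Take $\Lambda>0$ as in \eqref{lip} and set $G=f(x,u)+\Lambda u$. Near $\bar x$ we have
$$-\Delta_pu+\Lambda u\le G\le-\Delta_pv+\Lambda v .$$
Let $\bar u,\bar v$ solve $-\Delta_pw+\Lambda w=G$ in $B$ with boundary data $u,v$. By Remark \ref{elem}(a), $u\le\bar u\le\bar v\le v$. Thus $\bar u$ and $\bar v$ touch at $\bar x$, and they are not identical because their traces differ.

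For $u(x)\le s\le v(x)$, the number $G(x)-\Lambda s$ differs from $f(x,u(x))$ by at most $\Lambda(v-u)(x)$, which is small when $B$ is small. We may replace $(\bar u,\bar v,G)$ by $(-\bar v,-\bar u,-G)$. We may also multiply both functions by a positive constant, changing $G$ and $\Lambda$ accordingly. Dropping the bars, we reach the following situation:
\begin{equation}\label{red}
\begin{gathered}
u\le v\ \text{ are bounded $C^{1,\alpha}_{\loc}$ solutions of }-\Delta_pw+\Lambda w=G\in L^\infty(B),\quad\Lambda>0,\\
E=\{x\in B:\ u(x)<v(x)\}\ \text{ satisfies }\ \emptyset\neq E\ne B .
\end{gathered}
\end{equation}
In the case of Theorem \ref{main} we have in addition
\begin{equation}\label{osc}
|G(x)-\Lambda s-1|\le\e_0/2\qquad\text{for }x\in B,\quad u(x)\le s\le v(x).
\end{equation}
In the case of Theorem \ref{rough} we have instead $G-\Lambda u\ge c>0$ a.e. In both cases Theorem \ref{damascelli} gives
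\begin{equation}\label{wall}
\n u=\n v=0\qquad\text{on }\partial E\cap B .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a point $x_0\in\partial E\cap B$ that lies on the boundary of an open ball $B^*\subset E$. Take $R$ with $B_{4R}=B_{4R}(x_0)\subset\subset B$, and shrink $B^*$ so that $B^*\subset B_R$. We shall prove that $\n v(x_0)\ne0$, contradicting \eqref{wall}.

\medskip
\noindent{\bf Step 1:} a family of solutions between $u$ and $v$.
Given a continuous function $0\le\chi\le1$ and $t\in[0,1]$, let $u_t$ solve
$$-\Delta_pu_t+\Lambda u_t=G+t\chi\quad\text{in }B_{4R},\qquad u_t=u\quad\text{on }\partial B_{4R}.$$
Then $u_0=u$ and, by comparison,
\begin{equation}\label{lipt}
0\le u_{t+s}-u_t\le s/\Lambda\qquad\text{for }0\le t\le t+s\le1 .
\end{equation}
By Theorem \ref{reg}, $\|u_t\|_{C^{1,\alpha}(\overline B_{3R})}\le L$ with $L$ independent of $t$ and of $\chi$. By interpolation, $t\mapsto u_t$ is continuous in $C^1(\overline B_{3R})$.

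Let $\kappa_0$ be given by Theorem \ref{lower} for this $L$. By \eqref{wall}, the set
$$K=E\cap\overline B_{3R}\cap\{|\n u|\ge\kappa_0/4\}$$
is compact. We fix $\chi\in C_c(E\cap B_{4R})$ with $\chi=1$ on $K$. Then we fix $0<t_0\le\e_0/2$ so small that, for $0\le t\le t_0$,
$$u_t\le v\ \text{ on }\operatorname{supp}\chi,\qquad|\n u_t-\n u|\le\kappa_0/4\ \text{ in }B_{3R}.$$
The function $(u_t-v)^+\in W^{1,p}_0(B_{4R})$ vanishes on $\operatorname{supp}\chi$. Using it as a test function in the difference of the equations, we get
$$u\le u_t\le v\qquad\text{in }B_{4R},\quad0\le t\le t_0 .$$
It follows from \eqref{osc} that $u_t$ satisfies (H1). It follows from \eqref{wall} that $\n u_t=0$ on $\partial E\cap B_{4R}$. Hence the set $D_t=(E\cap B_{3R})\setminus Z_{u_t}$ satisfies (H2) for $u_t$.

\medskip
\noindent{\bf Step 2:} there is $c>0$ such that, for all $0\le t<t_0$ and $x\in E\cap B_R$,
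\begin{equation}\label{HJ}
\liminf_{s\downarrow0}\frac{u_{t+s}(x)-u_t(x)}s\ge c\,|\n u_t(x)|^\beta .
\end{equation}
If $\n u_t(x)=0$ this follows from \eqref{lipt}, so let $x\in D_t$. The quotients $z_s=(u_{t+s}-u_t)/s$ take values in $[0,1/\Lambda]$. By Remark \ref{elem}(b) they solve $-\dv(\bar A_s\n z_s)+\Lambda z_s=\chi$ in $D_t$, and $\bar A_s\to A_t=Da(\n u_t)$ locally uniformly in $D_t$ as $s\to0$. Take a sequence realizing the lower limit at $x$. By the Caccioppoli and De Giorgi--Nash estimates, a subsequence converges locally uniformly and weakly in $W^{1,2}_{\loc}(D_t)$ to a function $z\ge0$ with
\begin{equation}\label{lin}
-\dv(A_t\n z)+\Lambda z=\chi\qquad\text{in }D_t .
\end{equation}

Let $y\in D_t\cap B_{2R}$ with $|\n u_t(y)|\ge\kappa_0$. There is a small $\ell>0$, independent of $t$ and $y$, such that $B_{4\ell}(y)\subset B_{3R}$ and $|\n u_t|\ge\kappa_0/2$ in $B_{4\ell}(y)$. This ball is then contained in $D_t$ and in $K$, so $\chi=1$ there. Let $\eta\in C_c^\infty(B_{4\ell}(y))$ be a cut-off function equal to $1$ on $B_{2\ell}(y)$. Testing \eqref{lin} with $\eta^2/(z+\delta)$ gives
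$$\int\frac{\eta^2}{z+\delta}\le\int A_t\n\eta\cdot\n\eta+\Lambda\int\eta^2\le C\qquad\text{for all }\delta>0 .$$
By Jensen's inequality and \eqref{wh}, $z(y)\ge c_2$, with $c_2>0$ independent of $t$, of $y$ and of the sequence. Theorem \ref{lower}, applied to $u_t$, $D_t$ and $z/c_2$, now gives $z(x)\ge c_2\min\{1,|\n u_t(x)|\}^\beta$. Since $|\n u_t|\le L$, this proves \eqref{HJ}.

\medskip
\noindent{\bf Step 3:} with $m=\frac\beta{\beta-1}$, there is $C_0$ such that
\begin{equation}\label{almostmin}
v(x)\ge v(x_0)-C_0|x-x_0|^m\qquad\text{for }x\in\overline{B^*}.
\end{equation}
Fix $x\in B^*$, and set $x_t=x_0+\frac t{t_0}(x-x_0)$ and $\phi(t)=u_t(x_t)$. The function $\phi$ is Lipschitz on $[0,t_0]$, and $x_t\in B^*\subset E\cap B_R$ for $t>0$. We use \eqref{HJ}, the continuity of $t\mapsto u_t$ in $C^1$, and Young's inequality. For a.e.\ $t$,
$$\phi'(t)\ge c\,|\n u_t(x_t)|^\beta-\frac{|x-x_0|}{t_0}\,|\n u_t(x_t)|\ge-C|x-x_0|^m .$$
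Since $\phi(0)=u(x_0)=v(x_0)$ and $\phi(t_0)=u_{t_0}(x)\le v(x)$, we obtain \eqref{almostmin}.

\medskip
\noindent{\bf Step 4:} conclusion.
By the choice of $\sigma$ we have $m=1+\frac1{3\sigma}>\max\{2,p'\}$. Let $e$ be the inner unit normal to $\partial B^*$ at $x_0$. Let $\vartheta$ be a smooth function with $\vartheta=0$ on $[0,\frac12]$ and $\vartheta(1)=1$. Choose $c_p>0$ such that $-\Delta_p\big(c_p(1-|\xi|^{p'})\big)=\frac14$. For small $r$ we define, in the ball $B'=B_r(x_0+re)\subset B^*$,
$$\psi(x)=v(x_0)+r^{p'}\Big[c_p\big(1-|\xi|^{p'}\big)-C_0r^{m-p'}\vartheta(|\xi|)\,|\xi+e|^m\Big],\qquad\xi=\frac{x-x_0}r-e .$$
By scaling, $\Delta_p\psi$ equals the $p$-Laplacian in $\xi$ of the expression in brackets. The second term of that expression vanishes for $|\xi|\le\frac12$. In $\{\frac12\le|\xi|\le1\}$ it tends to zero in $C^2$ as $r\to0$, while the gradient of the first term does not vanish there. For small $r$ we therefore have, by \eqref{osc},
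$$-\Delta_p\psi\le\tfrac12\le-\Delta_pv\qquad\text{in }B'.$$
On $\partial B'$ we have $\psi=v(x_0)-C_0|x-x_0|^m\le v$. Hence $\psi\le v$ in $\overline{B'}$, with equality at $x_0$. It follows that
$$\partial_ev(x_0)\ge\partial_e\psi(x_0)=p'c_p\,r^{p'-1}>0,$$
which contradicts \eqref{wall}.
\end{proof}

When $p\ge2$ the weight in the equation for $v-u$ is bounded, and a De Giorgi iteration inside $E$ is enough.

\begin{proof}[Proof of Theorem \ref{rough}]
We start from \eqref{red}, with $F=G-\Lambda u\ge c$. Fix $x_0\in\partial E\cap B$ and $R\le1$ with $B_{2R}=B_{2R}(x_0)\subset\subset B$. Let $w=v-u$ and $Q=|\n u|+|\n v|$. Then $-\dv(\bar A\n w)+\Lambda w=0$, with $\bar A$ as in Remark \ref{elem}(b). For $k_0>0$ we set
$$k_j=\tfrac{k_0}2(1+2^{-j}),\quad r_j=R(1+2^{-j}),\quad E_j=\{0<w<k_j\}\cap B_{r_j},\quad Q_j=\sup_{E_j}Q .$$
The constants below do not depend on $k_0$ or $j$.

Let $\eta$ be a cut-off function supported in $B_{r_j}$ and equal to $1$ on $B_{r_{j+1}}$, with $|\n\eta|\le C2^j$. Set $\phi=(k_j-w)^+\eta$. We test the equation for $w$ with $(k_j-w)^+\eta^2$. Since $\n w=0$ outside $E$ and $Q^{p-2}$ is bounded,
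$$\int_EQ^{p-2}|\n\phi|^2\le C4^jk_0^2\,|E_j| .$$
By \eqref{wall}, Theorem \ref{reg} and Remark \ref{elem}(c), we have $-\dv(X\mathbf 1_E)=F\mathbf 1_E$. Testing with $\phi^2$ and using the Cauchy--Schwarz inequality,
$$\int_E\phi^2\le C\int_E|X|^2|\n\phi|^2\le CQ_j^p\int_EQ^{p-2}|\n\phi|^2 .$$
Since $\phi\ge2^{-j-2}k_0$ in $E_{j+1}$, we get
\begin{equation}\label{dg1}
|E_{j+1}|\le C16^jQ_j^p\,|E_j| .
\end{equation}

Now let $x\in E_{j+1}$ with $Q(x)>0$, and let $\ell=c\,2^{-j}Q(x)^b$ with $c$ small. Then $B_{4\ell}(x)\subset B_{r_j}$, the function $Q$ is comparable to $Q(x)$ in this ball, and Theorem \ref{moser} applies to $w$ there. It shows that $0<w<k_j$ in the ball with centre $x$ and radius $c\,2^{-j/\alpha_1}\ell$. Hence $Q_{j+1}\le C^{j+1}|E_j|^{1/(Nb)}$. Together with \eqref{dg1}, this gives
$$|E_{j+2}|\le C^{j+1}|E_j|^{1+p/(Nb)} .$$
We have $|E_0|\to0$ as $k_0\to0$. For $k_0$ small, the usual lemma on fast geometric convergence gives $|E_j|\to0$. Thus the open set $\{0<w<k_0/2\}\cap B_R$ has measure zero. This is impossible, because $x_0\in\partial E$.
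\end{proof}

\section{Directional derivatives and the Harnack inequality}

When the source is Lipschitz, the exponent $\beta$ of Theorem \ref{lower} can be replaced by $1$. This is the point of the next proof.

\begin{proof}[Proof of Theorem \ref{deriv}]
Let $F(x)=f(x,u(x))$, $z=\partial_eu$ and $E=\{z>0\}$. Suppose that there is a point $x_0\in\partial E\cap\Omega$. Replacing $(u,e)$ by $(-u,-e)$ if necessary, and multiplying $u$ by a constant, we may assume that $F\ge\frac12$ in $B_{3R}=B_{3R}(x_0)\subset\subset\Omega$. The function $F$ is Lipschitz in this ball, and for some $\Lambda>0$
\begin{equation}\label{ze}
-\dv(\partial_eX)=\partial_eF\ge-\Lambda z,\qquad\partial_eX=A\n z\ \text{ outside }Z_u .
\end{equation}
By \eqref{wh}, $q=0$ on $\partial E\cap B_{3R}$.

\medskip
\noindent{\bf Step 1:} $z\ge cq$ in $E\cap B_R$.
Taking $\zeta=q\varphi$ in \eqref{id} and integrating by parts on the right, we find
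\begin{equation}\label{idq}
\int A\n q\cdot\n\varphi=\int(\nu\cdot\n F-q\mathcal B)\,\varphi .
\end{equation}
Let $\psi$ be smooth, with $|\psi|\le1$, $\psi=1$ in $B_R$ and $\psi=-1$ near $\partial B_{2R}$. Define
$$h=\psi q+q^{1+\sigma},\qquad h'=\psi+(1+\sigma)q^\sigma,\qquad\text{so that}\quad\n h=h'\n q+q\n\psi .$$
Let $0<\kappa<1$. In the open set $U=E\cap B_{2R}\cap\{h>0,\ q<\kappa\}$ we have $\sigma q^\sigma\le h'\le3$. Let $0\le\varphi\in W^{1,2}\cap L^\infty$ have compact support in $U$. We use \eqref{idq} with $h'\varphi$ in place of $\varphi$, and obtain
$$\int A\n h\cdot\n\varphi=\int\Big[h'(\nu\cdot\n F-q\mathcal B)-\sigma(1+\sigma)q^{1+\sigma}|\n g|_A^2-A\n q\cdot\n\psi-\dv(qA\n\psi)\Big]\varphi .$$
The last two terms in brackets are bounded by $Cq^{p-1}(1+M)$. Set $Y=q^{p-1}M$. By \eqref{M} we have $Y\ge c$ and
$$\int A\n h\cdot\n\varphi+\Lambda\int h\varphi\le\int\big(CY-c\,q^{\sigma-(p-1)}Y^2\big)\varphi .$$
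Since $\sigma<p-1$, we can fix $\kappa$ so small that the right-hand side is nonpositive.

The set $E\cap\overline B_{2R}\cap\{q\ge\kappa\}$ is compact, so $h\le C_1z$ on it for some $C_1>0$. For every $\delta>0$, the function $(h-C_1z-\delta)^+\mathbf 1_{E\cap B_{2R}}$ then has compact support in $U$. Using it as a test function in the last inequality and in \eqref{ze}, we see that it vanishes. Hence $C_1z\ge h\ge q$ in $E\cap B_R$.

\medskip
\noindent{\bf Step 2:} conclusion.
Let $V=z^{p-1}$. In $E\cap B_R$ we have $\partial_eX=\mathcal A\n V$ with $\mathcal A=\frac1{p-1}z^{2-p}A$. This matrix is bounded and uniformly elliptic, because $z\le q\le C_1z$. By Theorem \ref{reg} and Remark \ref{elem}(c), $V\in W^{1,2}_{\loc}(B_R)$.

Outside $E$ we have $\n V=0$ and $\partial_eX=0$ a.e. Indeed $DX=0$ a.e.\ in $Z_u$, and $\n z=0$ a.e.\ in $\{z=0\}\setminus Z_u$. We set $\mathcal A=I$ outside $E$. Since $p\le2$ we have $z\le CV$, so \eqref{ze} gives
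$$-\dv(\mathcal A\n V)+CV\ge0\qquad\text{in }B_R .$$
As $V(x_0)=0$, \eqref{wh} implies that $V\equiv0$ near $x_0$. This contradicts $x_0\in\partial E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
We prove (i) in two steps and then construct the example in (ii).

\medskip
\noindent{\bf Step 1:} a Hardy inequality.
Fix $0<\theta<2p-3$ and set $\mu=p-1-\theta$, so that $\mu>2-p$. We claim that, for $R$ small,
\begin{equation}\label{hardyq}
\int q^{-\mu}\phi^2\le C\int|\n\phi|^2\qquad\text{for all }\phi\in C^1_c(B_{4R}).
\end{equation}
For this purpose we may multiply $u$ by a nonzero constant. So we assume that $-\Delta_pu=F$ in $B_{4R}$ with $|F-1|\le\e$, where $\e=\e(N,p,\theta)$ is small. The set $Z_u$ has measure zero, because $DX=0$ a.e.\ in it while $\dv X\ne0$.

Let $\Gamma(q)=q^{1+\theta}\min\{1,q/\delta\}$, so that $(1+\theta)\Gamma\le q\Gamma'\le3\Gamma$. For fixed $\delta$ we have $\Gamma q^{p-2}M^2\le C\Gamma q^{-p}|DX|^2\le C_\delta|DX|^2$, which is locally integrable. We may therefore take $\zeta=\Gamma(q)\phi^2$ in \eqref{id}: multiply it by a cut-off function of $q/\tau$ and let $\tau\to0$ by dominated convergence. Using \eqref{M} and \eqref{err}, we get
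$$(c\theta-C\e)\int\Gamma q^{p-2}M^2\phi^2\le C\int\Gamma q^{p-2}M|\phi||\n\phi| .$$
For small $\e$ this gives $\int\Gamma q^{-p}\phi^2\le C\int\Gamma q^{p-2}|\n\phi|^2\le C\int|\n\phi|^2$. Letting $\delta\to0$ proves \eqref{hardyq}.

\medskip
\noindent{\bf Step 2:} Moser's iteration.
By Theorem \ref{main} we may assume that $w=v-u>0$ in $B_{4R}$. We have $|\dv(\bar A\n w)|\le Cw$ and $cI\le\bar A\le Cq^{p-2}I$. Let $\gamma\in\R$ stay at a fixed positive distance from $\frac12$. Testing with $w^{2\gamma-1}\eta^2$ gives
\begin{equation}\label{cacc}
\int w^{2\gamma-2}|\n w|^2\eta^2\le C\int w^{2\gamma}\big(q^{p-2}|\n\eta|^2+\eta^2\big).
\end{equation}
The weight $q^{p-2}$ is locally integrable by \eqref{hardyq}. So the case $\gamma=0$ and the Poincar\'e inequality bound $\log w-\lambda$ in $L^2(B_{2R})$, where $\lambda=(\log w)_{B_{2R}}$.

For $\gamma\ne0$ let $\phi=w^\gamma$ and $\eta=\xi^n$. Here $\xi$ is a cut-off function between $B_s$ and $B_r$, with $R\le s<r\le2R$, and the integer $n$ satisfies $\mu(1-\frac1n)\ge2-p$. By H\"older's inequality and \eqref{hardyq},
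$$\int q^{p-2}\phi^2\xi^{2n-2}\le C\Big(\int|\n(\phi\xi^n)|^2\Big)^{1-1/n}\Big(\int_{B_r}\phi^2\Big)^{1/n}.$$
We insert this in \eqref{cacc} and apply the inequalities of Young and Sobolev. For some $\rho=\rho(N)>1$,
$$\Big(\int_{B_s}w^{2\gamma\rho}\Big)^{1/\rho}\le C\Big(\frac{1+|\gamma|}{r-s}\Big)^{2n}\int_{B_r}w^{2\gamma}.$$
We iterate along geometric sequences of exponents with ratio $\rho$. As in \cite{Mo}, we first reduce the initial exponent by a bounded factor, so that the sequence stays away from $\frac12$. This shows that $e^{-\lambda}w$ and $e^{\lambda}/w$ satisfy the hypotheses of Lemma \ref{bg}. Both are thus bounded in $B_R$, and (i) follows.

\medskip
\noindent{\bf Step 3:} the example.
Let $p\le\frac32$, $\Omega=(-1,1)^N$ and $u=-|x_1|^{p'}/p'$. Then $-\Delta_pu=1$ and $q^{p-2}=|x_1|^{-s}$, with $s=\frac{2-p}{p-1}\ge1$. Let $\varphi=(|x_1|-\frac12)^+$, and let $v_\e$ solve $-\Delta_pv_\e=1$ in $\Omega$ with boundary data $u+\e\varphi$. The functions $z_\e=(v_\e-u)/\e$ take values in $[0,1]$, so $v_\e\to u$ in $C^1_{\loc}$. They are positive by Theorem \ref{main}.

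Set $Q_\e=|\n u|+|\n v_\e|$, which is bounded in $L^p(\Omega)$. Testing the difference of the equations with $z_\e-\varphi$ gives
$$\int_\Omega Q_\e^{p-2}|\n z_\e|^2\le C\int_\Omega|x_1|^{-s}|\n\varphi|^2\le C .$$
By H\"older's inequality, $z_\e$ is bounded in $W^{1,p}(\Omega)$. Along a sequence $\e_j\to0$ it converges weakly to a function $z\ge0$, with $z-\varphi\in W_0^{1,p}(\Omega)$ and $\int_\Omega|x_1|^{-s}|\n z|^2<\infty$.

For a.e.\ $|x_1|<\frac12$, the function $z(x_1,\cdot)$ vanishes on the boundary of the cross-section. The Poincar\'e inequality therefore gives
$$\int_{-1/2}^{1/2}|x_1|^{-s}\|z(x_1,\cdot)\|_{L^p}^2\,dx_1<\infty .$$
The map $x_1\mapsto z(x_1,\cdot)$ is continuous in $L^p$ and $s\ge1$, so the trace of $z$ on $\{x_1=0\}$ is zero. By compactness of the trace operator, $\inf_{B_R(0)}z_{\e_j}\to0$ for every $R$.

On the other hand, $z$ solves $\dv(A\n z)=0$ in each half of the cube, and it equals $\frac12$ on the faces $x_1=\pm1$. Hence $z>0$ for $x_1\neq0$, and $\|z_{\e_j}\|_{L^\theta(B_R(0))}\to\|z\|_{L^\theta(B_R(0))}>0$. This proves (ii), with $v_j=v_{\e_j}$.
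\end{proof}

\end{document}
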